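\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hess}{Hess}

\title[Hyperbolic volume and local Gromov--Witten invariants]
{Hyperbolic volume and local Gromov--Witten invariants of del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the large degree asymptotics, in closed form, of the genus zero local
Gromov--Witten invariants of a del Pezzo surface of degree at least three,
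in every direction of the ample cone.
The exponential growth rate is a sum of values of the Lobachevsky function
over the $27$ lines of a cubic surface.
\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to determine how the genus zero local Gromov--Witten
invariant $N_\beta$ of a del Pezzo surface grows with the curve class $\beta$.
The main result, Theorem \ref{main}, is an asymptotic formula for each individual
ample class, in which both the exponent and the constant are explicit.

We describe the formula and its proof first, and the earlier work afterwards.
In what follows, $S$ is a complex del Pezzo surface with canonical class $K$ and
$K^2\geq 3$. Its Picard number is $r$, and $\iota$ is the largest integer
dividing $K$. For $\beta\in H_2(S,\R)$ we write $d=d(\beta)=-K\cdot\beta$.

\subsection{The volume of an ample class}
Recall that the Lobachevsky function
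$\Lambda(\theta)=-\int_0^\theta\log|2\sin\phi|\,\dd\phi$ is odd and
$\pi$-periodic. An ideal hyperbolic tetrahedron with dihedral angles $a,b,c$
has volume $\Lambda(a)+\Lambda(b)+\Lambda(c)$.
We blow up $S$ to a cubic surface and set
\[
V(\beta)=\frac d\pi\sum_L\Lambda\Big(\frac{\pi\,\beta\cdot L}{d}\Big),
\]
where $L$ runs over the $27$ lines (\S\ref{sec:volume}).
The lines can be divided into nine tritangent triples. Thus $\pi V(\beta)/d$ is
the total volume of nine ideal tetrahedra, some of which are flat when $K^2>3$.

\subsection{The asymptotic formula}
We show in \S\ref{sec:GW} that
\[
(-1)^{d-1}N_\beta\ \sim\
4\pi^2\iota\,\sqrt{\det G_\beta}\ \frac{e^{V(\beta)}}{d^{(r+5)/2}\,(\log d)^2}
\]
uniformly on closed subcones of the ample cone. Here $G_\beta$ is a matrix
whose entries are sums of cotangents (see Definition \ref{def:V}).
The Gopakumar--Vafa invariants obey the same formula.
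We do not treat higher genus, the degrees one and two, or the boundary of the
ample cone.

The proof attaches a nodal mirror curve to each ample direction
(\S\ref{sec:nodal}). The difficulty is to show that this curve, and no other
singular mirror curve, governs the coefficient $N_\beta$.
A Monge--Amp\`ere comparison for amoebas (\S\ref{sec:comparison}) allows us to
invert the mirror map all the way to the nodal curve (\S\ref{sec:inverse}).
Other singular curves may be met earlier, but they contribute only to classes
which are not ample (\S\ref{sec:sing}).

\subsection{Background in local mirror symmetry}
The idea that the conifold point controls the growth of instanton numbers goes
back to \cite{CDGP,BCOV}; see \cite{AKP} for a recent account.
For one-parameter local del Pezzo models, Klemm--Mayr--Vafa \cite{KMV} and
Klemm--Zaslow \cite[\S4.1]{KZ} predicted in this way a growth of the form
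$e^{cd}/(d^3\log^2d)$. The relevant period was related to Mahler measures in
\cite{MOY}, and the growth was studied by means of regulators by
Doran--Kerr \cite{DK}.

When $r>1$, a one-parameter model sees only the sum of $N_\beta$ over all classes
of a given degree. This leaves open the size of the individual invariants and
its dependence on the direction of $\beta$. Theorem \ref{main} answers this
question for ample classes. For $S=\PP^2$ it proves the genus zero prediction.

Several ingredients come from the theory of dimers and amoebas.
Sums of Lobachevsky functions occur as dimer entropies in \cite{CKP,Kenyon},
and Proposition \ref{nodal}(iii) is a formula of that kind.
Kenyon--Okounkov \cite[\S4.4]{KO} compared a rational Harnack curve with the other
Harnack curves having the same boundary data. We need an inequality in the
opposite direction, for complex curves. It rests on the results of
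Passare--Rullg{\aa}rd \cite{PR} and Mikhalkin--Rullg{\aa}rd \cite{MR}.

\section{The volume function}\label{sec:volume}
Blow up $S$ at $K^2-3$ general points to obtain a cubic surface $\tilde S$.
We regard $H_2(S,\Z)$ as a sublattice of $H_2(\tilde S,\Z)$.
Let $K^\perp\subset H_2(S,\Z)$ be the lattice of classes of degree zero.
If $\beta\in H_2(S,\R)$ is ample, then $\beta\cdot L=0$ for the lines contracted
to points of $S$, and $0<\beta\cdot L<d$ for the other lines.

\begin{definition}\label{def:V}
For an ample class $\beta\in H_2(S,\R)$ and $\gamma,\gamma'\in K^\perp$, we set
\begin{align*}
V(\beta)&=\frac d\pi\sum_L\Lambda\Big(\frac{\pi\,\beta\cdot L}{d}\Big),\\
G_\beta(\gamma,\gamma')&=\frac12\sum_L
\cot\Big(\frac{\pi\,\beta\cdot L}{d}\Big)(\gamma\cdot L)(\gamma'\cdot L),
\end{align*}
where $L$ runs over the lines of $\tilde S$ which are not contracted.
We denote by $\det G_\beta$ the Gram determinant in a $\Z$-basis of $K^\perp$.
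It is $1$ if $r=1$.
\end{definition}

Notice that the Hessian of $V$ in the directions of $K^\perp$ is
$-(2\pi/d)\,G_\beta$.

\begin{example}\label{examples}
(i) For $S=\PP^2$ and $\beta=kH$, there are fifteen lines with $\beta\cdot L=k$
and six with $\beta\cdot L=2k$. Hence $V(\beta)=27\Lambda(\pi/3)\,k/\pi$.\\
(ii) For $S=\PP^1\times\PP^1$ and $\beta=(a,b)$, the numbers
$a,\ b,\ a+b,\ 2a+b,\ a+2b$ occur as $\beta\cdot L$ with multiplicities
$5,5,10,1,1$. Since $d=2(a+b)$, we obtain
\[
V(\beta)=\frac{4d}{\pi}\Big(\Lambda\big(\tfrac{\pi a}{d}\big)
+\Lambda\big(\tfrac{\pi b}{d}\big)\Big),\qquad
\det G_\beta=\frac{4}{\sin(2\pi a/d)} .
\]
(iii) For a cubic surface and $\beta=-kK$, we have
$V(\beta)=81\Lambda(\pi/3)\,k/\pi$. The form $G_\beta$ is $\sqrt3$ times that of
the root lattice $E_6$, so $\det G_\beta=81$.
\end{example}

\begin{lemma}\label{concave}
If $\beta$ is ample, then $V(\beta)>0$ and $G_\beta$ is positive definite.
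\end{lemma}

\begin{proof}
For $\PP^1\times\PP^1$ see Example \ref{examples}(ii).
In the other cases we group the lines into the $45$ tritangent triples, each line
occurring five times. The three angles $\pi\beta\cdot L/d$ of a triple add up to
$\pi$. A triple containing a contracted line contributes zero identically.
Any other triple contributes the volume of an ideal tetrahedron. This is
positive, and its Hessian on the plane $a+b+c=\pi$ is negative definite
\cite{Rivin}.

It remains to see that triples of the second kind exist, and that no nonzero
$\gamma\in H_2(S,\R)$ is orthogonal to all their lines. This is clear if
$S=\tilde S$. Otherwise write $\tilde S$ as a blow-up of $\PP^2$ with exceptional
curves $E_1,\dots,E_6$, so that the contracted lines are $E_{n+1},\dots,E_6$ with
$n\le5$. Each of the fifteen lines $H-E_i-E_j$ lies in a triple of lines of this
form. A class orthogonal to all fifteen is a multiple of $2H-\sum E_i$, and it
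vanishes if it is also orthogonal to $E_6$.
\end{proof}

\section{Mirror curves and their amoebas}

\subsection{Toric models}\label{sec:toric}
Let $\tilde S_0$ be the toric surface whose rays pass through the nine boundary
lattice points of the triangle with vertices $(-1,-1)$, $(2,-1)$, $(-1,2)$.
It is deformation equivalent to a cubic surface, and $S$ is deformation
equivalent to a weak Fano toric surface $S_0$ obtained from $\tilde S_0$ by
equivariant blow-downs \cite[\S4]{KM}. We identify $H_2(S,\Z)$ with $H_2(S_0,\Z)$.

Let $b_i\in\Z^2$ be the generators of the rays of $S_0$ in counterclockwise order,
indexed periodically with period $p=r+2$. Let $D_i$ be the corresponding divisors
and put $v_i=b_{i+1}-b_i$. The $b_i$ are the boundary lattice points of a polygon
$\Delta$ whose only interior lattice point is $0$. We have $D_i^2\geq-1$ if $b_i$
is a vertex of $\Delta$, and $D_i^2=-2$ otherwise. The map
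$\gamma\mapsto(\gamma\cdot D_i)$ identifies $H_2(S,\Z)$ with the lattice of
relations among $b_1,\dots,b_p$.

For $\beta\in H_2(S,\R)$ with $d>0$, choose real numbers $\theta_i$ such that
\[
\theta_i-\theta_{i-1}=\alpha_i:=\pi\,\beta\cdot D_i/d .
\]
Then $\theta_{i+p}=\theta_i+\pi$ and $\sum_{i=1}^p\alpha_ib_i=0$. We set
\[
\mathcal V(\theta)=\sum_{1\le i<j\le p}\det(v_i,v_j)\,\Lambda(\theta_j-\theta_i).
\]

\begin{lemma}\label{toricV}
We have $V(\beta)=(d/\pi)\,\mathcal V(\theta)$.
\end{lemma}

\begin{proof}
Each summand of $\mathcal V$ depends only on the unordered pair $\{i,j\}$ modulo
$p$. Under an equivariant blow-up, one $v_i$ is replaced by two vectors with sum
$v_i$ which carry the same angle. This does not change $\mathcal V$.
So it suffices to prove the identity on $\tilde S_0$, for any class with $d>0$.

There are $27$ pairs $i<j<i+9$, up to the period, such that $v_j$ lies on the side
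following that of $v_i$. They have $\det(v_i,v_j)=1$ and give all the nonzero
summands. For such a pair, $L_{ij}=D_{i+1}+\dots+D_j$ is a chain consisting of one
$(-1)$-curve and some $(-2)$-curves. Hence $L_{ij}^2=K\cdot L_{ij}=-1$, and
$L_{ij}$ is the class of a line.

These classes are distinct. Indeed, a linear equivalence between two of the
chains is given by an integral linear function whose values at the vertices are
$0,0,0$ or a permutation of $1,-1,0$. The vertices are congruent modulo $3$, so the
function is zero. Since $\theta_j-\theta_i=\pi\beta\cdot L_{ij}/d$, the lemma follows.
\end{proof}

For $y\in(\C^*)^p$ we put $y^\beta=\prod_iy_i^{\beta\cdot D_i}$.
Let $W_y(x)$, $x\in(\C^*)^2$, be the Laurent polynomial without constant term
whose part supported on a side $b_i,\dots,b_j$ of $\Delta$ is
\begin{equation}\label{side}
y_i\,x^{b_i}\prod_{k=i}^{j-1}\Big(1+\frac{y_{k+1}}{y_k}\,x^{v_k}\Big).
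\end{equation}
The {\it mirror curve} $C_{u,y}$ is the closure of the zero set of $P=u-W_y$ in
the toric surface with moment polygon $\Delta$. For $\lambda\in\C^*$ and
$c\in(\C^*)^2$, the substitution
\begin{equation}\label{scaling}
u\mapsto\lambda u,\qquad y_i\mapsto\lambda c^{b_i}y_i
\end{equation}
replaces $P(x)$ by $\lambda P(cx)$ and $y^\beta$ by $\lambda^dy^\beta$.
For every $y$, the curve $C_{u,y}$ is smooth of genus one for general $u$.
This follows from Bertini's theorem: the base points cause no singularity
because $0$ has lattice distance one from each side.

\subsection{Preliminaries on amoebas}
Write $x_k=e^{\rho_k+\sqrt{-1}\vartheta_k}$ and $\Log x=\rho$.
The {\it amoeba} of $P$ is $\Log\{P=0\}$. The {\it Ronkin function} $R_P(\rho)$ is
the mean of $\log|P|$ over the torus $\Log^{-1}(\rho)$. It is jointly continuous in
$\rho$ and the coefficients \cite{Boyd}. For a convex function $f$, let
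$\mathrm{MA}(f)(E)=|\partial f(E)|$ be its Monge--Amp\`ere measure, where
$|\cdot|$ is the area. We use the following results of \cite{FPT,PR}.
\begin{itemize}
\item $R_P$ is convex, with subgradients in $\Delta$. On each component of the
complement of the amoeba it is affine with integral gradient, and distinct
components have distinct gradients. For a vertex $b_i$ we have
$R_P\geq\log|y_i|+\langle b_i,\rho\rangle$, with equality on one component.
\item On the amoeba, $\mathrm{MA}(R_P)$ is at least $\pi^{-2}$ times the area
\cite[Theorem 7]{PR}.
\item Near a regular value of $\Log$ on $\{P=0\}$, the curve is a union of graphs
$\vartheta=\vartheta(\rho)$, and
\begin{equation}\label{hess}
\Hess R_P=\frac1{2\pi}\sum_{\text{graphs}}M,\qquad
M=\pm\begin{pmatrix}\partial_1\vartheta_2&\partial_2\vartheta_2\\
-\partial_1\vartheta_1&-\partial_2\vartheta_1\end{pmatrix}.
\end{equation}
The graphs are counted with multiplicity. Each $M$ is symmetric and positive
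definite with determinant one. Over a regular value in the amoeba there are at
least two graphs.
\end{itemize}

The function $m(u,y)=\min R_P$ is continuous, by the lower bounds at the vertices.
The component with gradient $0$, if it exists, is called the {\it hole}.
Let $\mathcal H$ be the open set of all $(u,y)$ for which there is a hole.
Over a point of the hole, $\log P$ has a continuous branch on the torus.
Its mean $t(u,y)\in\C/2\pi\sqrt{-1}\,\Z$ is holomorphic on $\mathcal H$, and
$\operatorname{Re}t=m$. We put
\[
w=e^{-t},\qquad \varpi=\partial t/\partial u .
\]
For large $|u|$ there is a hole, and $w=u^{-1}+O(u^{-2})$.

\subsection{The nodal curve of an ample class}\label{sec:nodal}
Let $\beta\in H_2(S,\R)$ be ample. If $b_i$ is a vertex, then the class $D_i$ is
effective on $S$ by Riemann--Roch, so $\alpha_i>0$. If $b_i$ is not a vertex, then
exchanging $\theta_{i-1}$ and $\theta_i$ amounts to reflecting $\beta$ in the root
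$D_i$. This preserves the ample cone of $S$. Thus, after sorting the angles
belonging to each side, the sequence $\theta_i$ is nondecreasing, and it increases
strictly at the vertices. In particular the numbers
\[
\mu_i(\theta)=\frac{\partial\mathcal V}{\partial\theta_i}
=\sum_{j=1}^p\det(v_i,v_j)\log|2\sin(\theta_j-\theta_i)|
\]
are finite (terms with vanishing determinant are omitted). Their sum is zero.
We define $y(\beta)\in\R_{>0}^p$, up to a common factor, by
$y_{i+1}/y_i=e^{\mu_i(\theta)}$.

\begin{proposition}\label{nodal}
Let $y=y(\beta)$, $P^\circ=W_y(1,1)-W_y$ and $R^\circ=R_{P^\circ}$.\\
(i) $P^\circ$ defines an irreducible rational curve with a node at $x=(1,1)$.\\
(ii) $\mathrm{MA}(R^\circ)$ is $\pi^{-2}$ times the area measure of the amoeba.
The minimum of $R^\circ$ is attained only at $0$. Over a neighborhood of $0$ the curve
consists of two graphs $\pm\vartheta^\circ(\rho)$, and there $R^\circ$ is smooth with
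Hessian $M^\circ/\pi$, where $M^\circ$ is the matrix \eqref{hess} of either graph.\\
(iii) $d\cdot\min R^\circ=V(\beta)+\log y^\beta$.
\end{proposition}

\begin{proof}
Exchanging $\theta_{i-1}$ and $\theta_i$ on one side replaces $y_i$ by
$y_{i-1}y_{i+1}/y_i$. It preserves $W_y$, $y^\beta$ and $V(\beta)$. So we may assume
that the angles are sorted.

1. Put $z_i=e^{2\sqrt{-1}\theta_i}$ and define $x(\zeta)$ by
\[
x^\nu=\prod_{i=1}^p(1-\zeta/z_i)^{-\det(\nu,v_i)}\qquad(\nu\in\Z^2).
\]
Since $\sum\theta_iv_i=\pi b_1-\sum\alpha_ib_i=\pi b_1$, we have
$x(0)=x(\infty)=(1,1)$, and $x(1/\bar\zeta)=\overline{x(\zeta)}$.
The $z_i$ lie on a circle in cyclic order. Hence $x(\zeta)$ parametrizes a rational
Harnack curve with Newton polygon $\Delta$ (\cite[Proposition 4]{KO},
\cite[\S3.1]{Olarte}). For such a curve the amoeba has area $\pi^2|\Delta|$.
Moreover $\rho(\zeta)=\Log x(\zeta)$ maps the unit circle to the boundary of the
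amoeba, and the open unit disk diffeomorphically onto its interior \cite{MR,KO}.
The statement on $\mathrm{MA}(R^\circ)$ follows, since its total mass is $|\Delta|$.

2. For $|\zeta|<1$ let $\varphi_i=\arg(1-\zeta/z_i)$ and
$\theta_i(\zeta)=\theta_i+\varphi_i$. These are the angles of the points
$(z_i-\zeta)/(1-\bar\zeta z_i)$. Put
$\alpha_i(\zeta)=\theta_i(\zeta)-\theta_{i-1}(\zeta)$. Then $\alpha_i(\zeta)/\pi$ is
the harmonic measure of the arc from $z_{i-1}$ to $z_i$. We have
\begin{equation}\label{arg}
\arg x^\nu=\pi\det(\nu,a(\zeta)),\qquad
a(\zeta):=\frac1\pi\sum\alpha_i(\zeta)b_i=-\frac1\pi\sum\varphi_iv_i .
\end{equation}
As $\zeta\to z_i$, the point $a(\zeta)$ approaches the side of $v_i$, on which
$\det(v_i,\cdot)=-1$. Therefore $x^{v_i}(z_i)=-e^{-\mu_i(\theta)}$.
Comparing with \eqref{side}, we see that the curve has the equation $u=W_y$ for
some $u$. It is singular at $(1,1)$. This point is a node, because the Hessian of
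$W_y$ in the coordinates $\log x_k$ is positive definite. This proves (i).

3. On the unit torus we have $|W_y|\le W_y(1,1)$. So $0$ lies in the hole of
$u-W_y$ for $u>W_y(1,1)$, and by continuity $0$ minimizes $R^\circ$.
Equations \eqref{hess} and \eqref{arg} now give
$\nabla R^\circ(\rho(\zeta))=\pm a(\zeta)$, first up to a constant on the punctured disk,
and then on the whole disk. As $\zeta\to z_i$, $\rho$ tends to infinity along the
outer normal of the side which $a(\zeta)$ approaches. Since
$\langle\rho,\nabla R^\circ\rangle\geq0$, the sign is $+$. This proves (ii).

4. Let $\sigma^\circ$ be the Legendre transform of $R^\circ$. It is continuous on
$\Delta$, and $\dd\sigma^\circ(a)=\langle\rho,\dd a\rangle$. From
\[
|\sin(\theta_j(\zeta)-\theta_i(\zeta))|=
\frac{(1-|\zeta|^2)\,|\sin(\theta_j-\theta_i)|}{|1-\zeta/z_i|\,|1-\zeta/z_j|}
\]
and $\sum v_j=0$ we get $\mu_i(\theta(\zeta))-\mu_i(\theta)=\langle\rho,v_i\rangle$.
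Hence the function $F(\zeta)=\mathcal V(\theta(\zeta))+\sum\alpha_i(\zeta)\log y_i$ satisfies
\[
\dd F=\sum\langle\rho,v_i\rangle\,\dd\varphi_i=-\pi\langle\rho,\dd a\rangle .
\]
So $F+\pi\sigma^\circ(a)$ is constant. Let $\zeta$ tend to an interior point of the
arc belonging to a vertex $b_k$. Then $F\to\pi\log y_k$ and
$\sigma^\circ(a)\to\sigma^\circ(b_k)=-\log y_k$, so the constant is zero.
At $\zeta=0$ we obtain $\pi\min R^\circ=F(0)$. By Lemma \ref{toricV} this is (iii).
\end{proof}

\subsection{Comparison with curves without a hole}\label{sec:comparison}

\begin{proposition}\label{comparison}
Let $y^\circ=y(\beta)$ and $u^\circ=W_{y^\circ}(1,1)$. Suppose that
$|y_i|=y_i^\circ$ for all $i$ and that $(u,y)\notin\mathcal H$. Then
$m(u,y)\le m(u^\circ,y^\circ)$. If equality holds, then $(u,y)$ is obtained from
$(u^\circ,y^\circ)$ by \eqref{scaling} with $|\lambda|=|c_1|=|c_2|=1$.
\end{proposition}

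\begin{proof}
Let $R$ be the Ronkin function of $P=u-W_y$ and $\sigma$ its Legendre transform.
Like $\sigma^\circ$, it is a closed convex function, finite on the polygon $\Delta$, and
hence continuous there.

1. We have $\sigma=\sigma^\circ$ on $\partial\Delta$. Indeed, let $a$ lie on a side.
When $\rho$ moves along the outer normal of this side,
$\langle a,\rho\rangle-R(\rho)$ increases to the same expression formed with the
Ronkin function of \eqref{side}. By Jensen's formula, the latter depends only on
the $|y_i|$.

2. Let $E$ be a Borel subset of the interior of $\Delta$. As there is no hole,
$\partial\sigma(E)$ lies in the amoeba. Remove from it the null set where $R$ is not
differentiable, and call the remainder $E'$. Then $\partial R(E')\subset E$, so
\[
\mathrm{MA}(\sigma)(E)=|E'|\le\pi^2|\partial R(E')|\le\pi^2|E| .
\]
On the other hand, $E\subset\partial R^\circ(\partial\sigma^\circ(E))$, so
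Proposition \ref{nodal}(ii) gives $\pi^2|E|\le\mathrm{MA}(\sigma^\circ)(E)$.
The comparison principle \cite[Theorem 1.4.6]{Gutierrez} yields
$\sigma\geq\sigma^\circ$. Thus $R\le R^\circ$, and the inequality follows.

3. Assume that equality holds. Then $R^\circ(0)\le R\le R^\circ$, so the
subgradients of $R$ near $0$ are small. Since there is no hole, a disk around $0$
lies in the amoeba of $P$. On a small such disk consider the elliptic operator
$\mathcal Lf=\pi\operatorname{tr}\big((M^\circ)^{-1}\Hess f\big)$.
We have $\mathcal LR^\circ=2$. Each matrix $M$ in \eqref{hess} satisfies
$\operatorname{tr}((M^\circ)^{-1}M)\geq2$, with equality only if $M=M^\circ$.
Hence $\mathcal LR\geq2$ almost everywhere. As $R$ is convex, this also holds in
the sense of distributions.

By the strong maximum principle, $R=R^\circ$ on the disk. Consequently $M=M^\circ$
for every graph over an open set, and such a graph has the form
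$\vartheta=\pm\vartheta^\circ+\text{constant}$.
Since $P^\circ$ is irreducible and has the same Newton polygon as $P$, we get
$P(x)=\lambda P^\circ(cx)$ with $|c_1|=|c_2|=1$.
The vertex coefficients give $|\lambda|=1$. The roots of \eqref{side} show that
$y_{k+1}/y_k$ has the argument of $c^{v_k}$. Hence $y_i=\lambda c^{b_i}y_i^\circ$ for all $i$.
\end{proof}

\section{Local Gromov--Witten invariants of del Pezzo surfaces}\label{sec:GW}
The mirror theorem is recalled in \S\ref{sec:mirror} and the main theorem is stated
in \S\ref{sec:results}. The remaining subsections contain its proof.

\subsection{Local mirror symmetry}\label{sec:mirror}
For $\beta\in H_2(S,\Z)$ with $d>0$, let
\[
N_\beta=\int_{[\overline M_{0,0}(S,\beta)]^{vir}}e\big(R^1\mathrm{ft}_*\,ev^*K\big),
\]
where $\mathrm{ft}$ and $ev$ are the forgetful map and the evaluation map of
$\overline M_{0,1}(S,\beta)$. The Gopakumar--Vafa invariants $n_\beta$ are defined by
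$N_\beta=\sum_{k|\beta}k^{-3}n_{\beta/k}$. The surfaces $S$ and $S_0$ have the same
invariants \cite[\S2]{KM}.

Let $\mathcal H_0$ be the connected component of $\mathcal H$ containing the points with
$|u|$ large. Consider a point of $\mathcal H_0$ at which $C_{u,y}$ is smooth, and the
holomorphic form
\[
\omega=\frac1{2\pi\sqrt{-1}}\operatorname{Res}
\frac{\dd\log x_1\wedge\dd\log x_2}{P}.
\]
Take the difference of a torus over the hole and a torus over the component of a
fixed vertex $b_k$. It is null-homologous in $(\C^*)^2$. By the Gysin sequence, it is
homologous in $\{P\neq0\}$ to the tube over a unique class $A$ on the affine curve.
For any infinitesimal variation $\dot P$ of $(u,y)$ we obtain
\begin{equation}\label{variation}
\dot t=\dot y_k/y_k+\oint_A\dot P\,\omega,\qquad\text{in particular}\quad
\varpi=\oint_A\omega .
\end{equation}

The class $A$ is invariant under the monodromy in $\mathcal H_0$. It is primitive in
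$H_1(C_{u,y},\Z)$; this is verified in the proof of Lemma \ref{conifold}.
Choose $B$ with $A\cdot B=1$ and set
\[
q=\exp\Big(2\pi\sqrt{-1}\,\oint_B\omega\Big/\oint_A\omega\Big).
\]
This function is single valued and $|q|<1$. So it extends holomorphically to
$\mathcal H_0$, and to $u=\infty$. Near $u=\infty$ it is the Tate parameter of $C_{u,y}$.

We use the genus zero local mirror theorem in the following form
(\cite{CKYZ,Givental}; see also \cite[\S5]{DK}). For small $w$,
\begin{equation}\label{mirror}
\Phi(w,y):=w\frac{\partial\log q}{\partial w}
=K^2+\sum_{d(\beta)>0}(-1)^{d-1}d^3N_\beta\,y^\beta w^d ,
\end{equation}
and the value of $q/w^{K^2}$ at $w=0$ is a nonzero constant times $y^{-K}$.

Let us recall how this form follows from the usual one.
By \cite{Givental,CCIT}, the mirror map of the canonical bundle of $S_0$ is
$Q^\beta=(-1)^dy^\beta w^d$. The factorization \eqref{side} is the part of the mirror map due to the
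$(-2)$-curves \cite{CL}. The $H^4$-component of the $I$-function is
$\Pi=\frac12(\log Q)^2-\sum d\,N_\beta Q^\beta$, up to terms independent of $u$.
The functions $\varpi$ and $\varpi\,w\partial_w\Pi=-\partial_u\Pi$ solve the hypergeometric system
satisfied by the periods of $\omega$, and so does $\varpi\log q$.
A solution is determined by its logarithmic asymptotics at the large radius limit
\cite{Stienstra}. There both $w\partial_w\Pi$ and $\log q$ are asymptotic to
$\log Q^{-K}$ plus a constant; for $\log q$ this is the formula for the tropical
$j$-invariant \cite{KMM}. Hence $\log q-w\partial_w\Pi$ is constant, which gives \eqref{mirror}.

\subsection{Results}\label{sec:results}

\begin{theorem}\label{main}
Let $S$ be a del Pezzo surface of degree at least three. Let
$\mathcal C\subset H_2(S,\R)$ be a closed cone whose nonzero elements are ample.
For integral classes $\beta\in\mathcal C$ with $d=-K\cdot\beta\to\infty$, we have
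\[
N_\beta=(-1)^{d-1}\,
\frac{4\pi^2\iota\,\sqrt{\det G_\beta}\;e^{V(\beta)}}{d^{(r+5)/2}\,(\log d)^2}
\left(1+O\Big(\frac{\log\log d}{\log d}\Big)\right).
\]
The implied constant depends only on $S$ and $\mathcal C$.
The same formula holds for $n_\beta$.
\end{theorem}

\begin{example}
Put $\kappa=27\Lambda(\pi/3)/\pi=2.9075\ldots$\,. In the three cases of
Example \ref{examples}, the theorem gives
\begin{align*}
|n_{kH}|&\sim\frac{4\pi^2}{9}\,\frac{e^{\kappa k}}{k^3(\log k)^2},\\
|n_{(a,b)}|&\sim\frac{16\pi^2}{\sqrt{\sin(2\pi a/d)}}\,
\frac{\exp\big(\frac{4d}\pi(\Lambda(\frac{\pi a}d)+\Lambda(\frac{\pi b}d))\big)}
{d^{7/2}(\log d)^2},\\
|n_{-kK}|&\sim\frac{4\pi^2}{81}\,\frac{e^{3\kappa k}}{k^6(\log k)^2}.
\end{align*}
In the second formula $a/b$ stays in a compact subset of $(0,\infty)$.
\end{example}

\subsection{The inverse of the mirror map}\label{sec:inverse}
We first remove the redundancy \eqref{scaling}. Choose $\beta_0\in H_2(S,\Z)$ with
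$d(\beta_0)=\iota$, and write $\beta=(d/\iota)\beta_0+\beta'$ with $d(\beta')=0$.
Choose a subtorus $\T\subset\{y^{\beta_0}=1\}$ of $(\C^*)^p$ which maps isomorphically onto
$\operatorname{Hom}(K^\perp,\C^*)$. We write its points as $y=e^\eta$ with
$\eta\in\operatorname{Hom}(K^\perp,\C)$, so that $y^\beta=e^{\eta(\beta')}$.

Applying \eqref{scaling} with positive $\lambda$ and $c$, we move $y(\beta)$ to a point
$e^{\eta(\beta)}\in\T$. The node moves to another positive point.
Propositions \ref{nodal}(iii) and \ref{comparison} remain valid, with $u^\circ$ the
value of $W_y$ at the node.

Summation by parts gives $\sum\mu_i\,\dd\theta_i=-\sum\log y_i\,\dd\alpha_i$.
By Lemma \ref{toricV}, this means that $\eta(\beta)$ is minus the derivative of $V$ along
$K^\perp$. By Lemma \ref{concave}, $\beta\mapsto\eta(\beta)$ is therefore a local
diffeomorphism from the space of ample rays to $\operatorname{Hom}(K^\perp,\R)$.

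From now on we fix an ample class $\beta_*\in H_2(S,\R)$, and put $\eta_*=\eta(\beta_*)$ and
$y_*=e^{\eta_*}$. For real $\eta=\eta(\beta)$ near $\eta_*$, let $T(\eta)$ be the minimum of the
Ronkin function of the nodal curve. Proposition \ref{nodal}(iii) exhibits $T$ as a
Legendre transform. At $\eta=\eta(\beta)$ we thus have
\begin{equation}\label{legendre}
d\cdot T-\eta(\beta')=V(\beta),\qquad \nabla T=\beta'/d,\qquad
\Hess T=(2\pi G_\beta)^{-1}.
\end{equation}
Set $T_*=T(\eta_*)$ and
\[
\T_*=\{e^\eta\in\T\mid\operatorname{Re}\eta=\eta_*\},\qquad
X=\{|w|\le e^{-T_*}\}\times\T_* .
\]
We call the points $(\lambda e^{-T_*},y_*)$ with $\lambda^\iota=1$ the {\it conifold points}
of $X$. For such $\lambda$ there is $c$ with $\lambda c^{b_i}=1$ for all $i$. Hence
$C_{\lambda u,y}\cong C_{u,y}$ and $w(\lambda u,y)=\lambda^{-1}w(u,y)$, so all conifold points
behave alike.

\begin{lemma}\label{inverse}
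The inverse $u(w,y)$ of the mirror map continues from $w=0$ to a neighborhood of the
complement of the conifold points in $X$. For $w\neq0$ it is holomorphic, and
$(u(w,y),y)\in\mathcal H_0$.
\end{lemma}

\begin{proof}
Let $y\in\T_*$ and $U=\{u\mid m(u,y)>T_*\}\cup\{\infty\}$.
By Proposition \ref{comparison}, $w$ is holomorphic on $U$. Since $|w|=e^{-m}$ and $m$ is
continuous, $w$ maps $U$ properly to the disk $|w|<e^{-T_*}$. Its only zero is a simple
zero at $\infty$. Hence this map is an isomorphism.

Let $w_0$ lie on the boundary circle, and let $u_0$ be a limit point of $u(w,y)$ as
$w\to w_0$. Then $m(u_0,y)=T_*$. Suppose that $(u_0,y)\in\mathcal H$. Then
$\varpi(u_0,y)\ne0$, for otherwise some value of $w$ would be taken twice in $U$.
The implicit function theorem gives the continuation near $(w_0,y)$.

Suppose that $(u_0,y)\notin\mathcal H$. We show that $(w_0,y)$ is a conifold point.
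Proposition \ref{comparison} gives $u_0=\lambda u^\circ$ and $y^\beta=\lambda^dy_*^\beta$ for all
$\beta$. As $y\in\T$, this forces $\lambda^\iota=1$ and $y=y_*$. We may assume that $\lambda=1$.
Take $u_n\in U$ with $u_n\to u^\circ$ and $w(u_n,y)\to w_0$, and take $\rho_n$ in the hole of
$u_n-W_y$. Then $\rho_n$ tends to the unique minimum point of $R^\circ$.
On the limit torus, $P^\circ$ has positive real part except at the node.
So suitable continuous branches of $\arg(u_n-W_y)$ on $\Log^{-1}(\rho_n)$ converge, away
from the node, to the principal branch of $\arg P^\circ$.
They are uniformly bounded, because the variation of the argument of a Laurent
polynomial along a coordinate circle is bounded in terms of its degree.
The mean of $\arg P^\circ$ is zero by complex conjugation. Hence $w_0=e^{-T_*}$.
\end{proof}

\subsection{Singularities of $\Phi$}\label{sec:sing}
By Lemma \ref{inverse}, the singularities of $\Phi$ on $X$ can only be the conifold
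points and the zeros of $q$. We examine them in turn.

\begin{lemma}\label{conifold}
The function $T$ extends holomorphically to a neighborhood of $\eta_*$.
Put $s=t-T(\eta)$. For $\eta$ near $\eta_*$, the function $q$ continues without zeros to all
small $s\neq0$ with $|\arg s|\le3\pi/4$. There we have, uniformly,
\[
\Phi=\frac{4\pi^2}{s\,\log^2(1/s)}
\left(1+O\Big(\frac{\log\log|1/s|}{\log|1/s|}\Big)\right).
\]
\end{lemma}

\begin{proof}
Let $u^\circ(y)$ be the critical value of $W_y$ which continues the node, and let
$\epsilon=u-u^\circ(y)$. The nodal curve has arithmetic genus one, so it has no other singular
point. Thus a nearby curve is singular only if $\epsilon=0$. Let $\delta$ be the vanishing cycle.
Continuing $\varpi$ from $\epsilon>0$, the Picard--Lefschetz formula gives
\[
\varpi=f\ell+g,\qquad \ell=\log(1/\epsilon),\qquad
2\pi\sqrt{-1}\,f=\pm(A\cdot\delta)\oint_\delta\omega,
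\]
where $f$ and $g$ are holomorphic in $(\epsilon,\eta)$.

At $y=y_*$, let $h>0$ be the Hessian determinant of $W_y$ at the node in the coordinates
$\log x_k$. Then $|\oint_\delta\omega|=h^{-1/2}$ at $\epsilon=0$.
For $\epsilon>0$, $\varpi$ is the mean of $1/P$ over the torus through the node. On this torus
$P^\circ$ vanishes only at the node, so $\varpi\sim\ell/(2\pi\sqrt h)$.
Hence $f(0,\eta_*)>0$ and $A\cdot\delta=\pm1$. In particular $A$ is primitive, and we may
take $B=\pm\delta$. Since $|q|<1$, we obtain
\[
\log q=-4\pi^2f/\varpi=-4\pi^2/(\ell+g/f).
\]

Integrating $\varpi$, we find $t=T(\eta)+\epsilon(f_1\ell+g_1)$. Here $T,f_1,g_1$ are holomorphic and
$f_1=f$ at $\epsilon=0$. For real $\eta$ this $T$ is the function defined before, by the continuity
of $m$. The equation $\log(1/s)=\ell-\log(f_1\ell+g_1)$ can be solved for $\ell$ in the stated
sector by the contraction principle. The solution satisfies
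$\ell=\log(1/s)+O(\log\log|1/s|)$. Finally
\[
\Phi=-\frac1\varpi\frac{\partial\log q}{\partial\epsilon}
=\frac{4\pi^2\,(1+O(\epsilon))}{\epsilon\varpi\,(\ell+g/f)^2},
\qquad \epsilon\varpi=s\,(1+O(1/\ell)).\qedhere
\]
\end{proof}

By \eqref{legendre}, we have $\operatorname{Re}T(\eta)\le T_*$ for $e^\eta\in\T_*$ near $y_*$.
So the sector of Lemma \ref{conifold} contains all other points of $X$ near the conifold point
$(e^{-T_*},y_*)$.

\begin{lemma}\label{zeros}
Each local irreducible component of $\{q=0\}\subset\mathcal H_0$ has an equation
$w\,y^\gamma=\mathrm{constant}$, where $\gamma\in H_2(S,\Z)$ and $d(\gamma)=1$.
Such a class $\gamma$ is not ample.
\end{lemma}

\begin{proof}
For each $y$, only finitely many curves $C_{u,y}$ are singular. So at a general point of the
component, $y$ is general. Then the polynomials \eqref{side} have simple roots, and $W_y$ is a
Morse function. Thus the curve has only nodes, all in $(\C^*)^2$.
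Since $q=0$, its $j$-invariant is infinite, and some vanishing cycle $\delta$ is nonzero in the
homology of the nearby compact curve. The local monodromy is a positive power of the Dehn
twist along $\delta$, and it fixes the primitive class $A$. Therefore, on the affine curve,
$A\mp\delta$ is an integral combination of loops around the punctures.

We apply \eqref{variation} to a variation tangent to the component.
Then $\dot P$ vanishes at the node, so the integral over $\delta$ is zero in the limit.
The integral around the puncture $x^{v_i}=-y_i/y_{i+1}$ is
$\pm(\dot y_{i+1}/y_{i+1}-\dot y_i/y_i)$. Hence $w\prod y_i^{\gamma_i}$ is constant on the
component for some integers $\gamma_i$. The component is locally invariant under
\eqref{scaling}. This gives $\sum\gamma_ib_i=0$ and $\sum\gamma_i=1$, which is the first assertion.
If $\gamma$ were ample, the Hodge index theorem would give
$1=(K\cdot\gamma)^2\geq K^2\gamma^2\geq3$.
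\end{proof}

\subsection{Proof of Theorem \ref{main}}
We first remove the zeros of $q$. Consider a hypersurface $c\,y^\gamma w=1$ as in
Lemma \ref{zeros}, on which $q$ vanishes near some point of $X$. Its part over $\T_*$ is a
connected torus on which $|w|$ is constant, so this torus lies in $X$.
The function $q$ has no zeros in $X$ near the conifold points. By the identity theorem, the
torus therefore avoids them, and $q$ vanishes along the hypersurface, near the whole torus, with a
constant order. By compactness there are finitely many such hypersurfaces. Let
$E=\prod_k(1-c_ky^{\gamma_k}w)$ be the product of their equations with multiplicities, and put
\[
\Psi=\Phi-w\,\partial_w\log E .
\]
Then $\Psi$ is holomorphic near $X$ except at the conifold points. There it has the
expansion of Lemma \ref{conifold}. If $\iota>1$, then $E=1$, so $\Psi$ is a function of $w^\iota$
in every case. The subtracted series involves only multiples of the $\gamma_k$.
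Hence, for an ample class $\beta$, the coefficient of $y^\beta w^d$ in $\Psi$ is still
$(-1)^{d-1}d^3N_\beta$.

Next we estimate the coefficient $\Psi_d(\eta)$ of $w^d$, for $d$ divisible by $\iota$.
Let $\mathcal N$ be a small neighborhood of $\eta_*$, a product of a real and an imaginary ball.
For $\eta\in\mathcal N$, the function $\Psi$ is holomorphic in $z=e^{T(\eta)}w$ on a fixed disk of
radius greater than one, from which wedges with vertices at $z^\iota=1$ are removed. Near $z=1$ we
have $s=-\log z$. The transfer theorem of Flajolet--Odlyzko \cite{FO} says that, on such a
domain, a singularity $(1-z)^{-1}\log^{-2}\frac1{1-z}$ contributes
$(\log d)^{-2}(1+O(1/\log d))$ to the coefficient of $z^d$. It also says that $O$-terms with
logarithmic and iterated logarithmic factors transfer in the same way, with constants depending
only on the domain and the bounds. Thus
\begin{equation}\label{near}
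\Psi_d(\eta)=\frac{4\pi^2\iota\,e^{d\,T(\eta)}}{(\log d)^2}
\left(1+O\Big(\frac{\log\log d}{\log d}\Big)\right)\qquad(\eta\in\mathcal N).
\end{equation}
Over the rest of $\T_*$ there are no conifold points. By compactness and Cauchy's estimate,
there is $\varepsilon>0$ such that
\begin{equation}\label{far}
\Psi_d(\eta)=O\big(e^{d(T_*-\varepsilon)}\big)
\end{equation}
whenever $e^\eta\notin e^{\mathcal N}$ and $\operatorname{Re}\eta$ is close enough to $\eta_*$.

Now let $\beta$ be an integral class whose ray is close to that of $\beta_*$.
With $\eta=\eta(\beta)+\sqrt{-1}\,\xi$ we have
\[
(-1)^{d-1}d^3N_\beta=\frac1{(2\pi)^{r-1}}\int_{[-\pi,\pi]^{r-1}}
\Psi_d(\eta)\,e^{-\eta(\beta')}\,\dd\xi ,
\]
in the coordinates dual to a basis of $K^\perp$. By \eqref{far}, the part outside $\mathcal N$ is
$O(e^{V(\beta)-\varepsilon d/2})$. Inside $\mathcal N$, \eqref{legendre} gives
\[
d\cdot T(\eta)-\eta(\beta')=V(\beta)-\frac{d}{4\pi}\,G_\beta^{-1}(\xi,\xi)+O(d|\xi|^3).
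\]
The form $G_\beta$ is positive definite. So Laplace's method yields
\[
\frac1{(2\pi)^{r-1}}\int_{\eta\in\mathcal N}e^{d\,T(\eta)-\eta(\beta')}\,\dd\xi
=\frac{\sqrt{\det G_\beta}\;e^{V(\beta)}}{d^{(r-1)/2}}\,\big(1+O(d^{-1/2})\big),
\]
and the integral of the absolute value has the same order.
Together with \eqref{near}, this proves the formula for $N_\beta$, uniformly for rays near that of
$\beta_*$. Finitely many such neighborhoods cover $\mathcal C$.

Finally, M\"obius inversion gives $|n_\beta-N_\beta|\le\sum_{k\geq2}k^{-3}|N_{\beta/k}|$, where $k$
divides $\beta$. By what we have proved, this is $O(e^{V(\beta)/2})$.
By Lemma \ref{concave}, $V(\beta)/d$ has a positive lower bound on $\mathcal C\setminus\{0\}$.
Hence the formula also holds for $n_\beta$. \qed

\end{document}
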